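\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Caffarelli contraction theorem on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp analogue of Caffarelli's contraction theorem in the hyperbolic space $\Hy^n$, in every dimension $n\geq2$.
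The Gaussian measure is replaced by the probability measure $\mu_m$ with density proportional to $\cosh^{-m}d(o,\cdot)$, where $m\geq n$ is an integer.
We show that the normalized restriction of $\mu_m$ to any convex set of positive volume is a $1$-Lipschitz image of $\mu_m$, and that so is every probability measure $w^{-m}\vol$ with $\nabla^2w\geq wg$.
In the flat limit one recovers contractions of the Gaussian measure onto its log-concave perturbations.
In contrast with the Euclidean case, the $W_2$-optimal map need not be a contraction.
Our maps come from the inverse mean curvature flow in de Sitter space.
The same flow shows that every smooth $\CAT(1)$ two-sphere contracts onto the round one, with normalized area sent to normalized area.
\end{abstract}

\maketitle

\section*{Introduction}

This article is about $1$-Lipschitz transport maps on spaces with curvature bounded from above.
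Its purpose is to prove a contraction theorem in negative curvature.

Given probability measures $\mu$ and $\nu$ on metric spaces, we say that $\mu$ \emph{contracts onto} $\nu$ if $T_\#\mu=\nu$ for some $1$-Lipschitz map $T$.
Caffarelli \cite{Caf} proved that the standard Gaussian measure $\gamma$ on $\R^n$ contracts onto every probability measure $e^{-W}\gamma$ with $W:\R^n\to\R\cup\{+\infty\}$ convex, and that the Brenier map is such a contraction.
Thus isoperimetric, concentration and spectral estimates all pass from $\gamma$ to $e^{-W}\gamma$ with no loss in the constants.

This theorem is closely tied to the convex order.
By a result of Gozlan and Juillet \cite{GJ}, the optimal transport from $\mu$ to $\nu$ in $\R^n$ is given by a $1$-Lipschitz map exactly when $\nu$ equals the $W_2$-projection $\bar\mu$ of $\mu$ on the set of measures dominated by $\nu$ in convex order.
Fathi, Gozlan and Prod'homme \cite{FGP} reproved Caffarelli's theorem by checking this criterion.
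Recently, Gozlan, Malamut and Ohta \cite{GMO} showed that on every complete separable $\CAT(0)$ space the projection $\bar\mu$ exists, and that the optimal transport from $\mu$ to $\bar\mu$ is given by a $1$-Lipschitz map.
Since $\bar\mu$ is only defined implicitly, a basic question remains: does Caffarelli's theorem itself have an analogue in negative curvature?

We answer this question for the hyperbolic space $(\Hy^n,g_\Hy)$ of curvature $-1$.
Throughout, $n\geq2$ and $o\in\Hy^n$ is a fixed point.
For an integer $m\geq n$, consider the probability measure
\[
\mu_m:=\frac1{Z_m}\,\cosh^{-m}\bigl(d(o,\cdot)\bigr)\,\vol .
\]

\begin{thmintro}\label{thm:sets}
Let $m\geq n$ be an integer and let $K\subset\Hy^n$ be a convex set of positive volume.
Then there is a $1$-Lipschitz map $T:\Hy^n\to\Hy^n$ such that $T_\#\mu_m=\mu_m(\,\cdot\,|K)$.
\end{thmintro}

Nothing is assumed about the size, the position or the symmetries of $K$.
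In the Klein model, $\mu_{n+1}$ is the uniform measure on the Euclidean unit ball.
So the case $m=n+1$ says that \emph{the uniform measure on any convex body in the ball is the image of the uniform measure on the ball under a contraction of its Hilbert metric}.

Theorem~\ref{thm:sets} is a special case of the next result.
We call a function $w$ \emph{$\sinh$-convex} if $w''\geq w$ along unit speed geodesics, in the weak sense of Definition~\ref{def:sinh}.

\begin{thmintro}\label{thm:main}
Let $m\geq n$ be an integer and let $w:\Hy^n\to(0,+\infty]$ be a $\sinh$-convex function such that $\nu:=w^{-m}\vol$ is a probability measure.
Then $\mu_m$ contracts onto $\nu$.
\end{thmintro}

Letting $m\to\infty$ gives back the fact that $\gamma$ contracts onto $e^{-W}\gamma$ (Corollary~\ref{cor:flat}).
Smooth measures $\nu$ as above satisfy the curvature-dimension condition $\mathrm{CD}(m-n+1,n-m)$.
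Isoperimetric and first eigenvalue bounds for them are therefore available from the theory of nonpositive effective dimension \cite{Oht,Mil17}.
Theorem~\ref{thm:main} compares the whole spectrum (Corollary~\ref{cor:spectrum}).

Two departures from the Euclidean statement are necessary.
First, the contraction cannot always be the optimal map.
For every rotation invariant source with positive density and finite second moment, this fails already when $K$ is a half-space (Proposition~\ref{prop:optimal}).
In particular $\bar\mu\neq\nu$ there, so the strategy of \cite{FGP} does not carry over.
Second, $\mu_m$ does not contract onto $e^{-W}\mu_m$ for every geodesically convex $W$ (Remark~\ref{rem:busemann}).
On the other hand, the restriction to integer $m$ comes from our method, and we do not treat other sources (see however Remark~\ref{rem:real}).

The method also gives a result for positive upper curvature bounds.

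\begin{thmintro}\label{thm:spheres}
Let $\kappa>0$ and let $g$ be a smooth Riemannian metric on the two-sphere which is $\CAT(\kappa)$.
Then the normalized area measure of $g$ contracts onto that of the round sphere of curvature $\kappa$.
\end{thmintro}

Let us situate these results.
The construction of non-optimal contractions by reversing a parabolic flow is due to Kim and Milman \cite{KM}.
Contraction theorems in positive curvature were proposed by Milman \cite{Mil18} and by Beck and Jerison \cite{BJ}, and obstructions on the half-sphere were found in \cite{FFGZ}.
Lipschitz maps onto log-Lipschitz perturbations of weighted manifolds are built in \cite{FMS}, and Euclidean Lipschitz bounds for power-concave densities are proved in \cite{CFS}.
The idea of producing measure preserving contractions from the inverse mean curvature flow is not ours.
We recall it from 2026 preprints of B.-X.~Han and Z.-N.~Zhu and of S.~Aryan, which use convex hypersurfaces of the round sphere to treat positively curved targets.
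This attribution is from memory, and we use no statement from those works.
Theorem~\ref{thm:spheres} is a Lorentzian version of that idea.
Theorem~\ref{thm:main} needs two further ingredients: a conformal rescaling of the induced metric of a hypersurface of revolution, and a curvature inequality which makes the rescaled metric monotone (Proposition~\ref{prop:key}).
We do not know of an earlier theorem of this kind in negative curvature.

Section~\ref{sec:hyp} describes $\sinh$-convex functions and presents $\mu_m$ as an image of the uniform measure on $\Sp^m$.
Section~\ref{sec:flow} introduces the flow and proves that it converges.
Section~\ref{sec:reg} contains the key estimate, the proofs of Theorems~\ref{thm:sets} and~\ref{thm:main}, their consequences, and the two counterexamples.
Theorem~\ref{thm:spheres} is proved in Section~\ref{sec:spheres}.

\section{Hyperbolic space and convexity}\label{sec:hyp}

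\subsection{Models}

Let $\R^{1,n}$ denote $\R\times\R^n$ with the bilinear form $\la\xi,\eta\ra=-\xi_0\eta_0+\xi'\cdot\eta'$.
We take
\[
\Hy^n=\{\xi\in\R^{1,n}:\la\xi,\xi\ra=-1,\ \xi_0>0\},\qquad o=(1,0).
\]
Then $\cosh d(\xi,\eta)=-\la\xi,\eta\ra$, and in particular $\cosh d(o,\xi)=\xi_0$.
The \emph{Klein coordinate} $x=\xi'/\xi_0$ identifies $\Hy^n$ with the open unit ball of $\R^n$, and geodesics with chords.
We have $\xi_0=(1-|x|^2)^{-1/2}$ and $\vol=(1-|x|^2)^{-(n+1)/2}dx$, so that
\begin{equation}\label{eq:klein}
\mu_m=\frac1{Z_m}(1-|x|^2)^{(m-n-1)/2}\,dx .
\end{equation}

\subsection{Convex functions}

The following notion is called $\mathcal F(-1)$-convexity in \cite{AB}.

\begin{defi}\label{def:sinh}
A function $w:\Hy^n\to[0,+\infty]$ is \emph{$\sinh$-convex} if, for every constant speed geodesic $(\xi^t)_{t\in[0,1]}$ of length $\ell>0$ and every $t\in(0,1)$,
\begin{equation}\label{eq:sinh}
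w(\xi^t)\leq\frac{\sinh((1-t)\ell)}{\sinh\ell}\,w(\xi^0)+\frac{\sinh(t\ell)}{\sinh\ell}\,w(\xi^1).
\end{equation}
\end{defi}

For smooth $w$ this means $\nabla^2w\geq wg_\Hy$.
Equality holds for the functions $\cosh d(\eta,\cdot)$ and for exponentials of Busemann functions.
The class is stable under sums, positive multiples and suprema.

\begin{lem}\label{lem:klein}
A function $w$ is $\sinh$-convex if and only if $v:=w/\xi_0$ is a convex function of the Klein coordinate.
\end{lem}

\begin{proof}
Let $a,b$ be the coefficients in \eqref{eq:sinh}.
Then $\xi^t=a\xi^0+b\xi^1$.
Hence the Klein coordinates satisfy $x^t=(1-\theta)x^0+\theta x^1$, where $1-\theta=a\xi^0_0/\xi^t_0$ and $\theta=b\xi^1_0/\xi^t_0$.
Dividing \eqref{eq:sinh} by $\xi^t_0$ gives $v(x^t)\leq(1-\theta)v(x^0)+\theta v(x^1)$, and $\theta$ runs through $(0,1)$ when $t$ does.
\end{proof}

The targets in Theorem~\ref{thm:main} are thus the probability measures proportional to $v(x)^{-m}\mu_m$, with $v$ positive and convex.

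\subsection{Lifting to a sphere}

Put $k:=m-n\geq0$.
We write points of the unit sphere $(\Sp^m,g_\Sp)$ as $z=(x,\sigma)\in\R^n\times\R^{k+1}$, and denote the uniform probability measure by $\omega_m$.
The group $G:=O(k+1)$ acts on the variable $\sigma$.
On the complement $\Omega:=\{\sigma\neq0\}$ of its fixed point set, define
\[
\hat g:=\frac{g_\Sp}{|\sigma|^2},\qquad P(z):=\frac{(1,x)}{|\sigma|}\in\Hy^n .
\]
The Klein coordinate of $P(z)$ is $x$.

\begin{lem}\label{lem:lift}
We have $P_\#\omega_m=\mu_m$.
Moreover, let $F$ be a $G$-equivariant diffeomorphism of $\Sp^m$ such that $F^*\hat g\leq L^2\hat g$ on $\Omega$.
Then there is an $L$-Lipschitz map $T:\Hy^n\to\Hy^n$ with $T_\#\mu_m=P_\#F_\#\omega_m$.
\end{lem}

\begin{proof}
The map $z\mapsto(1,z)/|\sigma|=(P(z),\sigma/|\sigma|)$ is a diffeomorphism from $\Omega$ to $\Hy^n\times\Sp^k\subset\R^{1,m+1}$.
The vector $(1,z)$ is null and orthogonal to its derivatives, so this map pulls the product metric back to $\hat g$.
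In particular $\vol_{g_\Sp}=|\sigma|^m\,\vol_{\Hy^n}\otimes\vol_{\Sp^k}$.
Since $|\sigma|=1/\xi_0$ for $\xi=P(z)$, the first claim follows.

Being equivariant, $F$ preserves $\Omega$.
As $G$ is transitive on $\Sp^k$, the point $T(\xi):=P(F(\xi,\theta))$ does not depend on $\theta\in\Sp^k$.
The map $T$ multiplies lengths of curves by at most $L$, and $T\circ P=P\circ F$.
\end{proof}

\section{A geometric flow formulation}\label{sec:flow}

\subsection{Definition and main result}

In this section $m\geq2$ is any integer.
De Sitter space is the Lorentzian manifold
\[
\dS^{m+1}:=\{X\in\R^{1,m+1}:\la X,X\ra=1\}.
\]
A smooth immersion $X:\Sp^m\to\dS^{m+1}$ is \emph{spacelike} if the induced metric $g$ is Riemannian.
Its future unit normal $N$, orthogonal to $X$ and to $dX$, takes values in $\Hy^{m+1}$.
The shape operator $S$ is defined by $dN=dX\circ S$.
We put $h:=g(S\cdot,\cdot)$ and $H:=\operatorname{tr}S$.
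Then
\begin{equation}\label{eq:gauss}
\nabla^2X=h\,N-g\,X,
\end{equation}
the tensor $\nabla h$ is totally symmetric (Codazzi), and the plane spanned by principal directions with principal curvatures $\kappa_i,\kappa_j$ has sectional curvature $1-\kappa_i\kappa_j$ (Gauss).
We call $X$ a \emph{convex hypersurface} if it is spacelike and $S$ is positive definite.

Write $X=(X_0,X')$ and $\pi:=X'/|X'|$.
The fibres of this projection of $\dS^{m+1}$ to $\Sp^m$ are timelike.
So for spacelike $X$ the map $\pi:\Sp^m\to\Sp^m$ is a covering, hence a diffeomorphism.
Using $z=\pi$ as a parameter, we can write
\[
X=c\,(U,z),\qquad U:\Sp^m\to(-1,1),\qquad c:=(1-U^2)^{-1/2}.
\]
Let $\bar\nabla$ be the connection of $g_\Sp$ and put $y:=Uz+\bar\nabla U$.
Then
\begin{equation}\label{eq:graph}
g=c^2\,(g_\Sp-c^2\,dU^2),\qquad N=N_0\,(1,y),\qquad h=cN_0\,(\bar\nabla^2U+Ug_\Sp),
\end{equation}
where $N_0=(1-|y|^2)^{-1/2}$.
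The first two formulas are direct, and show that such a graph is spacelike exactly when $|y|<1$.
The third follows by pairing $N$ with
\[
\bar\nabla^2(U,z)=(\bar\nabla^2U+Ug_\Sp)\,(1,0)-g_\Sp\,(U,z).
\]
Consequently, $X$ is convex if and only if $|U|<1$ and $\bar\nabla^2U+Ug_\Sp>0$.
In that case $U$ is the support function of a convex body in the open unit ball of $\R^{m+1}$, whose boundary is parametrized by $y$.

We consider the \emph{inverse mean curvature flow}
\begin{equation}\label{eq:flow}
\partial_tX=-\frac NH .
\end{equation}
Along it, the induced metrics satisfy
\begin{equation}\label{eq:metric}
\partial_tg=-\frac{2h}H,\qquad\text{and hence}\qquad\vol_{g_t}=e^{-t}\,\vol_{g_0}.
\end{equation}
So the normalized volume measure does not depend on $t$.

\begin{thm}\label{thm:flow}
Every convex hypersurface is the initial value of a unique maximal solution of \eqref{eq:flow} by convex hypersurfaces.
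It is defined on a bounded interval $[0,t_*)$, and $N$ converges uniformly to a constant $p\in\Hy^{m+1}$ as $t\to t_*$.
\end{thm}

After a Lorentz transformation we may assume that $p=(1,0)$.
Then $U^2+|\bar\nabla U|^2=|y|^2$ tends to $0$, and \eqref{eq:graph} gives
\begin{equation}\label{eq:round}
\pi_t^*g_\Sp=(1+o(1))\,g_t\qquad\text{uniformly as }t\to t_* .
\end{equation}

The hypersurfaces $N(\Sp^m)\subset\Hy^{m+1}$ move by harmonic mean curvature.
So Theorem~\ref{thm:flow} is a dual form of the contraction of that flow to a point, for which we refer to Andrews, Hu and Li \cite{AHL}.
We claim no novelty for it.
We include a proof, since it is short and uses equations that we need later.

\subsection{Evolution equations}

From now on $\nabla$ and $\Delta$ refer to $g_t$, and
\[
\Box:=H^2\partial_t-\Delta .
\]
For a field of endomorphisms $Q$ we write $Q(a,b):=g(Qa,b)$.
Time derivatives are applied to $Q$ as an endomorphism.

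\begin{lem}\label{lem:evol}
Along \eqref{eq:flow}, we have
\begin{gather}
\Box X=mX-2HN,\qquad\Box N=-|S|^2N,\qquad\Box\frac1H=\frac{m-|S|^2}H,\label{eq:boxX}\\
\Box S=2HS^2-(m+|S|^2)S-\frac2H\,\nabla H\otimes\nabla H.\label{eq:boxS}
\end{gather}
\end{lem}

\begin{proof}
Put $f:=1/H$.
Differentiating $\la N,X\ra=0$, $\la N,dX\ra=0$ and $\la N,N\ra=-1$ in time gives $\partial_tN=-\nabla f-fX$.
By \eqref{eq:gauss} and the Codazzi equation,
\[
\Delta X=HN-mX,\qquad\Delta N=\nabla H+|S|^2N-HX.
\]
The first two identities follow.
The tangential part of the time derivative of $dN=dX\circ S$ is
\begin{equation}\label{eq:dtS}
\partial_tS=-\nabla^2f-f\,\Id+fS^2 .
\end{equation}
Its trace gives the third identity.
Finally, the Gauss and Codazzi equations yield Simons' identity
\[
\Delta S=\nabla^2H+(m+|S|^2)S-H\,\Id-HS^2 .
\]
Together with \eqref{eq:dtS} and $-H^2\nabla^2f=\nabla^2H-\frac2H\nabla H\otimes\nabla H$, it gives \eqref{eq:boxS}.
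\end{proof}

We use the tensor maximum principle in the following form, whose last assertion is a case of the refinement due to Andrews \cite{And}.

\begin{lem}\label{lem:max}
Let $t_0>0$, and let $Q$ be a smooth self-adjoint field which is positive semidefinite near $z_0$ for $t\leq t_0$.
Suppose that $Qe=0$ at $(z_0,t_0)$ for a unit vector $e$.
Then, at this point and for every tangent vector $q$,
\[
(\partial_tQ)(e,e)\leq0,\qquad(\nabla_qQ)(e,e)=0,\qquad(\Delta Q)(e,e)\geq4(\nabla_eQ)(e,q)-2Q(q,q).
\]
In particular $(\Box Q)(e,e)\leq0$.
\end{lem}

\begin{proof}
The function $t\mapsto g_t(Qe,e)$ is nonnegative before $t_0$ and vanishes at $t_0$.
The derivative of $g_t$ does not contribute to its derivative there, because $Qe=0$.
This gives the first claim.

At time $t_0$, extend $e$ and $q$ by parallel transport along geodesics from $z_0$.
The function $Q(e,e)$ has a minimum at $z_0$.
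This gives the second claim, and $(\nabla^2_{a,a}Q)(e,e)\geq0$ for all $a$.
Along the geodesic $\tau\mapsto\exp(\tau e)$, the function $Q(e-\tau q,e-\tau q)$ also has a minimum at $\tau=0$, so
\[
(\nabla^2_{e,e}Q)(e,e)-4(\nabla_eQ)(e,q)+2Q(q,q)\geq0 .
\]
Summing over an orthonormal basis containing $e$ proves the third claim.
For the final assertion take $q=0$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Up to a time dependent reparametrization, obtained by solving an ordinary differential equation, \eqref{eq:flow} is equivalent to the scalar equation
\begin{equation}\label{eq:scalar}
\partial_tU=-\frac1{cN_0H},\qquad H=cN_0\operatorname{tr}_g(\bar\nabla^2U+Ug_\Sp).
\end{equation}
Where $H>0$, this equation is strictly parabolic and concave in $\bar\nabla^2U$.
So there is a unique smooth convex solution on a maximal interval $[0,t_*)$.
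Let $L_t$ be the convex body with support function $U(\cdot,t)$.

\emph{Bounds of order one.}
By \eqref{eq:scalar} the bodies $L_t$ decrease, so they stay in a compact subset of the open unit ball.
Hence $X$ and $N$ are bounded and, in the graph parametrization, $g$ is uniformly equivalent to $g_\Sp$.
At a spatial maximum of $U$ we have $N_0=c$ and $S\leq U\,\Id$ by \eqref{eq:graph}, so $\partial_tU\leq-1/(mc^2)$.
Thus $\max U$ decreases at a rate bounded from below.
It stays positive, because $L_t$ has interior points, and so $t_*<\infty$.

\emph{Curvature bounds.}
As $S>0$, we have $|S|\leq H$.
By \eqref{eq:boxX}, $\Box(e^{2t}/H)>0$.
Hence the minimum of $e^{2t}/H$ does not decrease, and $H$ is bounded from above.

Next let $W:=S^{-1}$.
In an orthonormal frame, \eqref{eq:boxS} gives
\[
\Box W=(m+|S|^2)W-2H\,\Id+\frac2H\,W\nabla H\otimes W\nabla H-2\sum_lW(\nabla_lS)W(\nabla_lS)W .
\]
Evaluate this on $(e,e)$ and put $a:=We$.
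In a frame of principal directions, the Codazzi equation and the Cauchy--Schwarz inequality show that the last sum equals
\[
\sum_{j,l}\frac{(\nabla_ah_{jl})^2}{\kappa_j}\geq\sum_j\frac{(\nabla_ah_{jj})^2}{\kappa_j}\geq\frac{(\nabla_aH)^2}H .
\]
Therefore $(\Box W)(e,e)\leq(m+|S|^2)W(e,e)$.
Put $\psi:=Ce^{3t}/H$, with $C$ so large that $Q:=\psi\,\Id-W$ is positive definite at $t=0$.
If $Q$ had a unit null vector $e$ at some first time, we would get
\[
(\Box Q)(e,e)\geq(3H^2-2|S|^2)\,\psi>0,
\]
contrary to Lemma~\ref{lem:max}.
So there is $\theta>0$ such that
\begin{equation}\label{eq:pinch}
S\geq\theta H\,\Id\qquad\text{on }[0,t_*).
\end{equation}

\emph{The set $L_*:=\bigcap_tL_t$ has empty interior.}
We follow an argument of Tso \cite{Tso}.
Suppose that $\bar y$ is an interior point, and let $\bar p=\bar p_0(1,\bar y)\in\Hy^{m+1}$.
There are constants $\delta,C>0$ such that, on $[0,t_*)$,
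\[
\chi:=-\la X,\bar p\ra=c\,\bar p_0\,(U-\bar y\cdot z)\in[2\delta,C],\qquad-\la N,\bar p\ra\leq C .
\]
By \eqref{eq:boxX}, $\Box\chi\geq m\chi-2CH$.
Put $Z:=1/(H(\chi-\delta))$.
If the maximum of $Z$ on $\Sp^m\times[0,t]$ is attained at a positive time, then $\nabla Z=0$ and $\Box Z\geq0$ there, so
\[
mZ(\chi-\delta)\geq\Box\frac1H\geq Z\,\Box\chi\geq Z\,(m\chi-2CH).
\]
At that point $H\geq m\delta/(2C)$, and hence $Z\leq2C/(m\delta^2)$.
It follows that $Z$ is bounded, so $H$ is bounded from below.

By \eqref{eq:pinch}, the principal curvatures now stay between two positive constants.
So $U$ is bounded in $C^2$ and \eqref{eq:scalar} is uniformly parabolic.
Krylov's $C^{2,\alpha}$ estimate for concave uniformly parabolic equations \cite{Kry} and the Schauder estimates then bound all derivatives of $U$.
The solution has a smooth convex limit at $t_*$ and can be continued, which contradicts maximality.

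\emph{The set $L_*$ is a point.}
Extend $U(\cdot,t)$ to a $1$-homogeneous convex function on $\R^{m+1}$, and let $D^2U$ be its Euclidean Hessian.
By \eqref{eq:graph}, \eqref{eq:pinch} and the uniform equivalence of $g$ and $g_\Sp$, there is $\theta'>0$ such that, for every unit vector $a$,
\[
D^2U(a,a)\geq\theta'\Bigl(1-\frac{(a\cdot z)^2}{|z|^2}\Bigr)\operatorname{tr}D^2U\qquad\text{on }\R^{m+1}\setminus\{0\}.
\]
As $t\to t_*$, $U$ converges locally uniformly to the support function $U_*$ of $L_*$, which therefore satisfies the same inequality in the sense of distributions.
Take $a$ normal to an affine hyperplane containing $L_*$.
Then $D^2U_*(a,a)=0$, so $\operatorname{tr}D^2U_*\leq0$ outside the line $\R a$.
Since $U_*$ is convex, its Hessian vanishes on $\R^{m+1}\setminus\R a$, which is connected because $m\geq2$.
Thus $U_*$ is linear and $L_*$ is a point.
As $y$ takes its values in $L_t$, it converges uniformly to this point, and the claim on $N$ follows from \eqref{eq:graph}.
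\end{proof}

\section{Regularity of the transport map}\label{sec:reg}

\subsection{Key convexity estimate}

Let $m=n+k$ again, and let $G=O(k+1)$ act on the last $k+1$ coordinates of $\R^{1,m+1}$.
Let $X$ be a $G$-equivariant convex hypersurface.
Denote by $\Sigma$ its component in $\R^{k+1}$, and put $s:=|\Sigma|$.
Since $\pi$ is an equivariant diffeomorphism, $s$ is comparable to $|\sigma|$.
In particular $s>0$ exactly on $\Omega$.
By \eqref{eq:graph},
\begin{equation}\label{eq:below}
\frac g{s^2}\leq\pi^*\hat g\qquad\text{on }\Omega .
\end{equation}

A smooth equivariant map $\Sp^m\to\R^{k+1}$ vanishes where $\sigma=0$, and elsewhere it is parallel to $\sigma$.
So the component of $N$ in $\R^{k+1}$ equals $\varrho\,\Sigma$, for a smooth bounded function $\varrho$ on $\Omega$.
When $k\geq1$, $\varrho$ is the principal curvature along the orbits of $G$.
We put
\[
B:=\varrho\,\Id-S .
\]
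By uniqueness, the flow preserves equivariance.
The bounds on $\varrho$ and $s/|\sigma|$ are uniform on compact subintervals of $[0,t_*)$.

\begin{prop}\label{prop:key}
Consider the flow \eqref{eq:flow} starting from an equivariant convex hypersurface.
If $B\geq0$ on $\Omega$ at $t=0$, then $B\geq0$ on $\Omega\times[0,t_*)$.
Consequently, the metrics $g_t/s_t^2$ on $\Omega$ are nondecreasing in $t$.
\end{prop}

\begin{proof}
By \eqref{eq:flow}, $\partial_ts=-\varrho s/H$.
With \eqref{eq:metric} this gives
\[
\partial_t\Bigl(\frac g{s^2}\Bigr)=\frac2{Hs^2}\,g(B\cdot,\cdot),
\]
so the second assertion follows from the first.

\emph{The equation for $B$.}
Put $q:=\nabla\log s$.
We take the components in $\R^{k+1}$ of $dN=dX\circ S$ and of \eqref{eq:boxX}:
\[
d(\varrho\Sigma)=d\Sigma\circ S,\qquad\Box\Sigma=(m-2H\varrho)\Sigma,\qquad\Box(\varrho\Sigma)=-|S|^2\varrho\,\Sigma .
\]
Expanding and taking scalar products with $\Sigma/s^2$, we obtain
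\begin{equation}\label{eq:rho}
\nabla\varrho=-Bq,\qquad\Box\varrho=2H\varrho^2-(m+|S|^2)\varrho+2g(\nabla\varrho,q).
\end{equation}
Subtracting \eqref{eq:boxS} gives
\begin{equation}\label{eq:boxB}
\Box B=2H(\varrho\,\Id+S)B-(m+|S|^2)B+\frac2H\,\nabla H\otimes\nabla H-2B(q,q)\,\Id .
\end{equation}
The last term has the wrong sign, and $q$ is unbounded near the boundary of $\Omega$.
A barrier proportional to $1/s$ will deal with both difficulties.

\emph{The barrier.}
Fix $\delta>0$ and put $\beta:=\delta e^{2t}/s$.
By Kato's inequality, $\Delta s\geq\Sigma\cdot\Delta\Sigma/s=(H\varrho-m)s$.
Hence
\begin{equation}\label{eq:boxbeta}
\frac{\Box\beta}\beta=2H^2+H\varrho+\frac{\Delta s}s-2|q|^2\geq2H^2+2H\varrho-m-2|q|^2 .
\end{equation}
Let $Q:=B+\beta\,\Id=(\varrho+\beta)\Id-S$.
Since $\nabla\beta=-\beta q$, \eqref{eq:rho} gives
\begin{equation}\label{eq:gradQ}
\nabla(\varrho+\beta)=-Qq .
\end{equation}

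We claim that $Q$ is positive definite on $\Omega\times[0,t_*)$.
This is so at $t=0$.
On each compact time interval it is also true where $|\sigma|$ is small, since $B$ is bounded.
If the claim fails, there is therefore a first time $t_0>0$, a point of $\Omega$ and a unit vector $e$ with $Qe=0$.
We compute at that point.

By \eqref{eq:gradQ}, $\nabla_e(\varrho+\beta)=0$ and $\nabla_q(\varrho+\beta)=-Q(q,q)$.
By Lemma~\ref{lem:max}, $(\nabla_qQ)(e,e)=0$.
The Codazzi equation thus gives
\[
(\nabla_eQ)(e,q)=-(\nabla_eS)(e,q)=-(\nabla_qS)(e,e)=(\nabla_qQ)(e,e)-\nabla_q(\varrho+\beta)=Q(q,q).
\]
The last inequality of Lemma~\ref{lem:max} becomes
\[
(\Delta Q)(e,e)\geq2Q(q,q)=2B(q,q)+2\beta|q|^2 .
\]
Since $Be=-\beta e$, \eqref{eq:boxB} gives
\[
(\Box B)(e,e)\geq\bigl(m+|S|^2-2H\varrho-2HS(e,e)\bigr)\beta-2B(q,q).
\]
Add these two inequalities and the bound for $\Box\beta$ from \eqref{eq:boxbeta}.
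All terms involving $q$ or $\varrho$ cancel, and we are left with
\[
H^2(\partial_tQ)(e,e)\geq\bigl(2H^2-2HS(e,e)+|S|^2\bigr)\beta>0,
\]
because $S(e,e)\leq H$.
This contradicts Lemma~\ref{lem:max} and proves the claim.
Letting $\delta\to0$ gives $B\geq0$.
\end{proof}

\subsection{The initial hypersurface}

We now encode the target measure by a hypersurface close to the future boundary of de Sitter space.
The convexity of $v$ becomes the inequality $B\geq0$.

\begin{lem}\label{lem:initial}
Let $v:\R^n\to(0,+\infty)$ be smooth and convex.
For small $\ep>0$ there is an equivariant convex hypersurface with $B\geq0$ such that, uniformly as $\ep\to0$,
\begin{equation}\label{eq:initial}
\ep^2g=(1+O(\ep^2))\,v(x)^{-2}g_\Sp\quad\text{on }\Sp^m,\qquad\frac g{s^2}=(1+O(\ep^2))\,\hat g\quad\text{on }\Omega .
\end{equation}
\end{lem}

\begin{proof}
The function $\varphi(a,x):=a\,v(x/a)$ is smooth, positive, convex and $1$-homogeneous on $(0,+\infty)\times\R^n$.
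By the implicit function theorem, for small $\ep$ the equation
\[
U^2+\ep^2\varphi(U,x)^2=1,\qquad z=(x,\sigma)\in\Sp^m,
\]
has a $G$-invariant solution $U<1$ with $U=1+O(\ep^2)$ in every $C^j$ norm.
Then $\bar\nabla^2U+Ug_\Sp>0$, so $X=c\,(U,z)$ is an equivariant convex hypersurface.
We have $\ep c=1/\varphi(U,x)$ and $s=c|\sigma|$.
Since $\varphi(1,x)=v(x)$ and $c^2dU^2=O(\ep^2)$, \eqref{eq:initial} follows from \eqref{eq:graph}.

View $\varphi$ as a function on the half-space $\{X_0>0\}$ of $\R^{1,m+1}$, independent of the last $k+1$ coordinates.
Then $\varphi(X)=1/\ep$ on the hypersurface.
Put $\zeta:=d\varphi_X(N)$.
As $\ep\to0$ we have $U\to1$ and $y\to z$, so $\zeta/N_0\to\varphi(1,x)$ uniformly by Euler's identity.
Hence $\zeta>0$ for small $\ep$.

The Lorentzian gradient of $\varphi$ at $X$ is orthogonal to $dX$, and its product with $X$ is $1/\ep$.
It is therefore equal to $X/\ep-\zeta N$.
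Its component in $\R^{k+1}$ vanishes, which means that $\varrho\zeta=1/\ep$.
Differentiating $\varphi(X)=1/\ep$ twice and using \eqref{eq:gauss}, we get
\[
0\leq D^2\varphi(dX,dX)=\frac g\ep-\zeta h=\zeta\,(\varrho g-h).
\]
Thus $B\geq0$.
\end{proof}

\subsection{Proof of the contraction theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:klein}, $\nu$ is proportional to $v(x)^{-m}\mu_m$ for a convex function $v$ with values in $(0,+\infty]$.

Suppose first that $v$ is smooth, positive and convex on all of $\R^n$.
Let $\tilde\nu$ be the probability measure on $\Sp^m$ proportional to $v(x)^{-m}\omega_m$, so that $P_\#\tilde\nu=\nu$.
Run the flow from the hypersurface of Lemma~\ref{lem:initial}.
The point $p$ of Theorem~\ref{thm:flow} is fixed by $G$, so it lies in $\R^{1,n}\times\{0\}$.
Apply to the whole flow a time preserving Lorentz transformation of $\R^{1,n}$ which sends $p$ to $(1,0)$.
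This changes neither $g_t$, nor $s_t$, nor the equivariance.
Let $\pi_t$ be the projections associated with the transformed flow.

By \eqref{eq:initial}, Proposition~\ref{prop:key} and \eqref{eq:below},
\[
\hat g\leq(1+C\ep^2)\frac{g_0}{s_0^2}\leq(1+C\ep^2)\frac{g_t}{s_t^2}\leq(1+C\ep^2)\,\pi_t^*\hat g ,
\]
where $C$ depends only on $v$ and $m$.
So the equivariant diffeomorphism $F:=\pi_t^{-1}$ satisfies $F^*\hat g\leq(1+C\ep^2)\hat g$.

The measure $F_\#\omega_m$ is the normalized volume of $\pi_t^*g_\Sp$.
By \eqref{eq:round} and \eqref{eq:metric}, it converges in total variation to the normalized volume of $g_0$ as $t\to t_*$.
By \eqref{eq:initial}, the latter converges in total variation to $\tilde\nu$ as $\ep\to0$.
Choose $\ep_j\to0$, and for each $j$ a time close enough to the corresponding $t_*$.
Lemma~\ref{lem:lift} gives $(1+C\ep_j^2)^{1/2}$-Lipschitz maps $T_j:\Hy^n\to\Hy^n$ with $(T_j)_\#\mu_m\to\nu$.
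By Lemma~\ref{lem:compact} in the appendix, $\mu_m$ contracts onto $\nu$.

Now let $v$ be general.
By Lemma~\ref{lem:compact}, the set of measures onto which $\mu_m$ contracts is weakly closed.
Replacing $v$ by $v+\delta$ and using monotone convergence, we may assume that $v\geq\delta>0$.
There are affine functions $\ell_1,\ell_2,\dots$ whose supremum is the lower semicontinuous envelope of $v$, and this envelope equals $v$ almost everywhere in the ball.
The functions
\[
v_j:=\frac1j\log\Bigl(e^{j\delta}+\sum_{i\leq j}e^{j\ell_i}\Bigr)
\]
are smooth and convex on $\R^n$, are at least $\delta$, and converge to $v$ almost everywhere in the ball.
By bounded convergence, the probability measures proportional to $v_j^{-m}\mu_m$ converge to $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Let $w$ be a suitable multiple of $\cosh d(o,\cdot)$ on $K$, and $+\infty$ outside $K$.
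It is $\sinh$-convex, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rem}\label{rem:real}
If $w$ is $\sinh$-convex, then so is $w^r$ for $r\geq1$, because the coefficients in \eqref{eq:sinh} have sum at most $1$.
Hence $\mu_m$ also contracts onto every probability measure $w^{-\alpha}\vol$ with $w$ positive and $\sinh$-convex and with $\alpha\geq m$ real.
We do not know whether Theorem~\ref{thm:main} holds for the sources $\mu_m$ with $m$ not an integer.
\end{rem}

\subsection{Consequences of Theorem~\ref{thm:main}}

For a probability measure $\nu$ on $\Hy^n$ and $j\geq0$, put
\[
\lambda_j(\nu):=\inf_V\ \max_{f\in V\setminus\{0\}}\frac{\int|\nabla f|^2\,d\nu}{\int f^2\,d\nu}.
\]
Here $|\nabla f|$ is the local Lipschitz constant, and $V$ runs over the $(j+1)$-dimensional spaces of bounded Lipschitz functions which inject into $L^2(\nu)$.
For $\nu=\mu_m(\,\cdot\,|K)$ with $K$ a convex body, these are the Neumann eigenvalues of the weighted Laplacian on $K$.
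The next statement is an instance of Milman's contraction principle \cite{Mil18}.

\begin{cor}\label{cor:spectrum}
For $\nu$ as in Theorem~\ref{thm:main}, we have $\lambda_j(\nu)\geq\lambda_j(\mu_m)$ for every $j$.
\end{cor}

\begin{proof}
The map $f\mapsto f\circ T$ is an isometry from $L^2(\nu)$ into $L^2(\mu_m)$, and $|\nabla(f\circ T)|\leq|\nabla f|\circ T$.
\end{proof}

We also recover Caffarelli's theorem, apart from the identification of the map.

\begin{cor}\label{cor:flat}
The Gaussian measure $\gamma$ on $\R^n$ contracts onto every probability measure $e^{-W}\gamma$ with $W:\R^n\to\R\cup\{+\infty\}$ convex.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:compact} and dominated convergence, we may assume that $W$ is bounded from below.
For large $m$, apply Theorem~\ref{thm:main} with $v(x)=\exp(W(\sqrt m\,x)/m)$, and use the coordinate $\sqrt m\,x$.
By \eqref{eq:klein}, the source and the target converge in total variation to $\gamma$ and $e^{-W}\gamma$ as $m\to\infty$.
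In this coordinate, $mg_\Hy$ dominates the Euclidean metric and converges to it locally uniformly.
So the maps are $(1+o(1))$-Lipschitz on every Euclidean ball, and Lemma~\ref{lem:compact} applies.
\end{proof}

\subsection{Two Euclidean features which do not survive}

As in \cite{GMO}, $\eta\leq_{\mathrm{cvx}}\nu$ means that $\int f\,d\eta\leq\int f\,d\nu$ for all Lipschitz convex functions $f$.
By \cite[Theorem~1]{GMO}, for $\mu,\nu$ of finite second moment on a complete separable $\CAT(0)$ space, $W_2(\mu,\cdot)$ has a unique minimizer $\bar\mu$ on $\{\eta\leq_{\mathrm{cvx}}\nu\}$, and the optimal transport from $\mu$ to $\bar\mu$ is given by a $1$-Lipschitz map on the support of $\mu$.

\begin{prop}\label{prop:optimal}
Let $\mu$ be a probability measure on $\Hy^n$ with positive density and finite second moment, invariant under the isometries fixing $o$.
Let $K=\{\xi_1\geq0\}$ and $\nu=\mu(\,\cdot\,|K)$.
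Then no $1$-Lipschitz map induces a $W_2$-optimal plan from $\mu$ to $\nu$.
In particular $\bar\mu\neq\nu$.
\end{prop}

\begin{proof}
Suppose that $T$ is $1$-Lipschitz and optimal.
Since $T$ is continuous and $\mu$ has full support, $T$ takes its values in $K$, and its graph is the support of the optimal plan.
So cyclical monotonicity gives
\begin{equation}\label{eq:mono}
d^2(\xi,T\xi)+d^2(\eta,T\eta)\leq d^2(\xi,T\eta)+d^2(\eta,T\xi),\qquad\forall\xi,\eta\in\Hy^n .
\end{equation}
The optimal plan is unique, because $\mu$ is absolutely continuous \cite{FF}.
Hence $T$ commutes with the reflection in the hyperplane $M:=\{\xi_2=0\}$, which preserves $\mu$ and $\nu$.
It follows that $T(M)\subset M$, and so $d(T\xi,M)\leq d(\xi,M)$.
The function $d(\cdot,M)$ is even in $\xi_1$, so it has the same law under $\mu$ and under $\nu$.
Therefore $d(T\xi,M)=d(\xi,M)$ almost everywhere, and then everywhere by continuity.

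Take $\eta\in M\setminus K$, so that $a:=d(\eta,T\eta)>0$.
Let $e_2$ be the unit vector of the coordinate $\xi_2$, and put $\xi^\tau:=\cosh(\tau)\eta+\sinh(\tau)e_2$ for $\tau>0$.
Then $d(T\xi^\tau,M)=\tau$ and $d(T\xi^\tau,T\eta)\leq\tau$, so
\[
T\xi^\tau=\cosh(\tau)\,T\eta\pm\sinh(\tau)\,e_2 .
\]
This gives $\cosh d(\xi^\tau,T\xi^\tau)\geq(\cosh a-1)\cosh^2\tau$, and hence $d(\xi^\tau,T\xi^\tau)\geq2\tau-O(1)$.
On the other hand, $d(\xi^\tau,T\eta)$ and $d(\eta,T\xi^\tau)$ are at most $\tau+a$.
This contradicts \eqref{eq:mono} for large $\tau$.
\end{proof}

\begin{rem}\label{rem:busemann}
The measure $\mu_m$ does not contract onto all its log-concave perturbations.
Let $b=\log(\xi_0-\xi_1)$, which is a Busemann function and hence is convex.
Take $n-1<\alpha<m$.
The integral of $e^{-\alpha b}$ over the sphere of radius $r\geq1$ about $o$ is of order $e^{\alpha r}$.
So $e^{-\alpha b}\mu_m$ is a finite measure, which gives mass of order $e^{-(m-\alpha)r}$ to the complement of $B(o,r)$.
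For a $1$-Lipschitz image of $\mu_m$, this mass is $O(e^{-(m-n+1)r})$, which is of smaller order.
\end{rem}

\section{A contraction theorem for $\CAT(\kappa)$ spheres}\label{sec:spheres}

By \eqref{eq:metric}, the unrescaled metrics $g_t$ decrease along the flow.
So every convex hypersurface of de Sitter space contracts onto the round sphere.
In dimension two, the induced metrics of such hypersurfaces are described by a theorem of Schlenker \cite{Sch}:
\emph{a smooth Riemannian metric on $\Sp^2$ with curvature less than $1$, all of whose closed geodesics have length greater than $2\pi$, is induced by a smooth spacelike embedding in $\dS^3$.}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
By scaling, we may assume that $\kappa=1$.
Then $g$ has curvature at most $1$.
Its closed geodesics have length at least $2\pi$, because local geodesics of length at most $\pi$ in a $\CAT(1)$ space are minimizing \cite[Proposition~II.1.4]{BH}.
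For $\ep>0$, the metric $g_0:=(1+\ep)g$ therefore satisfies the assumptions of Schlenker's theorem.
By the Gauss equation, the resulting surface has $\det S>0$.
After reversing the time direction if necessary, it is convex.

Run the flow from this surface, normalized as in \eqref{eq:round}.
For $t$ close to $t_*$, we have
\[
\pi_t^*g_\Sp\leq(1+\ep)\,g_t\leq(1+\ep)\,g_0=(1+\ep)^2g .
\]
So $\pi_t:(\Sp^2,g)\to(\Sp^2,g_\Sp)$ is $(1+\ep)$-Lipschitz.
The metrics $g_t$ and $g$ have the same normalized area measure, and by \eqref{eq:round} its image under $\pi_t$ converges to $\omega_2$ as $t\to t_*$.
Letting $\ep\to0$ and applying Lemma~\ref{lem:compact} completes the proof.
\end{proof}

As in Corollary~\ref{cor:spectrum}, it follows that each eigenvalue of the Laplacian of $g$ is at most the corresponding eigenvalue of the round sphere of curvature $\kappa$.

\appendix
\section{Compactness of transport maps}

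\begin{lem}\label{lem:compact}
Let $E$ and $E'$ be proper metric spaces.
Let $\mu_j,\mu$ be probability measures on $E$ with $\mu_j\to\mu$ in total variation.
Let $T_j:E\to E'$ be Borel maps such that $\limsup_j\operatorname{Lip}(T_j|_D)\leq1$ for every ball $D\subset E$.
If $(T_j)_\#\mu_j$ converges weakly to a probability measure $\nu$, then $\mu$ contracts onto $\nu$.
\end{lem}

\begin{proof}
The measures $(T_j)_\#\mu$ also converge weakly to $\nu$.
Choose open balls $D\subset E$ and $D'\subset E'$ with $\mu(D)>1/2$ and $\nu(D')>1/2$.
For large $j$ we have $\mu(T_j^{-1}(D'))>1/2$, so $T_j(D)$ meets $D'$.
By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a $1$-Lipschitz map $T$.
Dominated convergence gives $T_\#\mu=\nu$.
\end{proof}

\end{document}
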